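\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Ot}{\tilde{O}}

\begin{document}
\title{Balanced Separators in $n^{1/2+\delta}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show how to estimate the value of the balanced separator problem on an arbitrary unweighted undirected graph while looking at a polynomially small fraction of its vertices, with an error that does not grow with the graph. The tool is a probabilistic spectral embedding: a locally computable map into $n^{O(\delta)}$ dimensions in which any given sparse cut is nearly linear, unless much of the graph falls apart into small sets. In time $n^{1/2+O(\delta)}$, and up to a constant factor in the balance, it gives
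\begin{itemize}
\item An $O(1/\delta)$-approximation of the spectral semidefinite relaxation of the balanced separator problem. This trade-off is optimal.
\item An algorithm that distinguishes graphs with a balanced cut of conductance $\varepsilon$ from graphs with no balanced cut of conductance $O(\sqrt{\varepsilon/\delta})$.
\item A tolerant tester for the spectral gap that loses only a factor $O(1/\delta)$ in the gap.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

Lee \cite{Lee} showed that cut problems can be approximated without reading all the edges of a graph. His sparsifier yields an $O(\sqrt{\log n})$-approximation for the balanced separator problem after $\Ot(n+n/OPT)$ queries, where $OPT$ is the best ratio of cut value to number of vertices. However, a sparsifier visits every vertex, so it saves nothing on a graph that is already sparse. We ask whether the value of the problem can be estimated in time polynomially smaller than the number of \emph{vertices}, with no assumption on the graph.

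\subsection{Previous results on sublinear time algorithms for cut problems}

Goldreich and Ron \cite{GR00} proposed to test expansion by counting collisions of random walks. The analyses in \cite{CS,KS,NS} lead to an $n^{1/2+\delta}$ time algorithm that distinguishes bounded degree graphs of conductance $\phi$ from graphs that are far from having conductance $\Omega(\delta\phi^2)$. This does not estimate the balanced separator value, because the tester may reject an expander to which a few small sets are poorly attached. The algorithms for cluster structure in \cite{CPS,CKKMP,GKLMS} similarly need every cluster to be an expander.

Kale, Peres and Seshadhri \cite{KPS} and Peng \cite{Peng} allow a corrupted part, but lose a factor $\log n$. For our problem, arguments of this kind separate conductance $\varepsilon$ from $\sqrt{\varepsilon\log n}$, which says nothing once $\varepsilon\ge1/\log n$. To our knowledge, it was open whether $o(n)$ queries can distinguish a graph with a bisection of conductance $\varepsilon$ from a graph whose balanced cuts all have conductance $0.01$, for any constant $\varepsilon>0$.

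Peng and Shen \cite{PS} study the related problem of testing for a large induced expander. Tolerant testers for the maximum cut problem appear in \cite{PY,Yos}, and Fei and Rubinfeld \cite{FR} ask the analogous question about constant tolerance for that problem.

\subsection{Random walks and traps}

A cut of conductance $\varepsilon$ changes the distribution of a walk of length $\Theta(\log n)$ by only $n^{-O(\varepsilon)}$. A \emph{trap}, that is, a small set in which a walk can stay for a long time, changes it much more. So traps hide the cut even when they occupy a tiny part of the graph.

Polynomial time algorithms, such as that of Orecchia and Vishnoi \cite{OV}, penalize traps by multiplicative weights. This takes $\log n$ adaptive rounds, which is too many to simulate locally. We use a random process instead. Walks that appear trapped arrive one at a time. Each is accepted with a probability exponentially small in the penalty along it, and then adds to that penalty. The accepted walks are exactly the greedy maximal independent set of a random conflict graph. Hence the local algorithm of Nguyen and Onak \cite{NO}, as analyzed by Yoshida, Yamamoto and Ito \cite{YYI}, computes the penalty at a vertex in time $n^{1/2+O(\delta)}$.

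We cannot afford this for each of $\sqrt n$ walks. But only the $n^{O(\delta)}$ walks that collide need a weight, so the two square roots add instead of multiplying. Once traps are penalized, the walk is close to a matrix of rank $n^{O(\delta)}$. The dichotomy between small sets and low rank is that of Arora, Barak and Steurer \cite{ABS}. Learning a low rank walk from collisions with a few landmarks follows \cite{CKKMP,GKLMS}.

\subsection{Our contribution}

Let $X_0$ be a vertex drawn from the distribution $\pi$ proportional to the degrees, and let $X_1$ be a random neighbor of $X_0$. For a function $x$ on the vertices with values in a Euclidean space, let
\[
\En(x)=\tfrac12\E|x(X_0)-x(X_1)|^2,\qquad \Var(x)=\E|x(X_0)-\E x(X_0)|^2 .
\]
The balanced separator value and its spectral relaxation are
\begin{align*}
\Phi_b(G)&=\min\{\mathrm{Cut}(S)/\vol(S):\ b\le\pi(S)\le1/2\},\\
\gamma_b(G)&=\min\{\En(x)/\Var(x):\ |x(u)|\le1\text{ for all }u,\ \Var(x)\ge b\}.
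\end{align*}
Thus $\gamma_b$ is the spectral gap, except that functions concentrated on few vertices are ignored. It is nondecreasing in $b$. Lemma \ref{lem:round} gives $\gamma_{b/2}\le2\Phi_b$ and $\Phi_{b/8}\le7\sqrt{\gamma_b}$.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds. Let $0<\delta\le c$ and $n^{-\delta}\le b,\varepsilon\le1$. There is an $\Ot(n^{1/2+C\delta})$ time algorithm in the general graph model that, with probability $2/3$, accepts if $\gamma_b(G)\le\varepsilon$ and rejects if $\gamma_{cb}(G)>C\varepsilon/\delta$.
\end{thm}

There is no assumption on the degrees or on the expansion of $G$. Theorem \ref{thm:lower} shows that the ratio $O(1/\delta)$ is the best possible for this running time. We derive three consequences.
\begin{itemize}
\item The same time suffices to distinguish $\Phi_b\le\varepsilon$ from $\Phi_{\Omega(b)}>O(\sqrt{\varepsilon/\delta})$. For constant $\delta$, this is the guarantee of Cheeger's inequality.
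\item The spectral gap has a tolerant tester that loses only a factor $O(1/\delta)$. Goldreich and Ron posed expansion testing in terms of eigenvalues, while the analyses in \cite{CS,KS,NS} pass through conductance and lose polynomially in the gap.
\item On regular graphs whose sets of size at most $n^{1-\delta}$ expand, $n^{1/2+O(\delta)}$ queries give a constant factor approximation.
\end{itemize}
Our algorithms estimate the value and do not output a cut. We do not know whether $o(n)$ queries can remove the square root of Cheeger's inequality on all graphs.

\subsection{Definitions}

Graphs are simple, undirected and have no isolated vertices. The notation $\Ot$ hides powers of $\log n$. Arithmetic operations and draws from standard distributions take unit time.

\begin{defn}[General Graph Model]
The algorithm knows $n$. It may ask for the $i$-th vertex, for the degree of a vertex, and for the $i$-th neighbor of a vertex.
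\end{defn}

\begin{defn}[Chain]
A \emph{chain} is a symmetric, positive semidefinite, stochastic matrix $P$ on $N$ states. The algorithm knows a number $M\in[N,2N]$. It may draw a uniform state, and it may take a random step from any state.
\end{defn}

Lemma \ref{lem:chain} turns a graph into a chain. For a chain, $\mu$ is the uniform measure, and $\langle\cdot,\cdot\rangle$, $\norm\cdot$ and $\norm\cdot_1$ are taken with respect to $\mu$. A walk is \emph{stationary} if it starts from $\mu$. We define $\En$, $\Var$ and $\gamma_b(P)$ as above using a stationary walk, so $\En(x)=\langle x,(I-P)x\rangle\le\norm x^2$. Given a parameter $\gamma$, a set $B$ and a real function $h$, let
\[
Q_B(h)=\norm{h}^2-2\norm{h1_B}^2-\En(h)/\gamma .
\]
So $Q_B(h)>0$ says that $h$ has low energy and lies mostly outside $B$.

\section{Probabilistic Spectral Embedding}\label{sec:embed}

Fix a chain, $0<\delta\le1/12$ and $0<\gamma\le1$. Put
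\[
\Gamma=M^\delta,\qquad\lambda=\delta\gamma/12,\qquad t=\lceil\ln\Gamma/\lambda\rceil,\qquad s=\sqrt M/\Gamma^6 .
\]
Throughout this section we assume $\Gamma\ge(1000/\lambda)^4$. It follows that $s\ge1$, $\ln\Gamma\ge30$ and $12\ln M\le t\le\sqrt\Gamma/100$.

\begin{defn}
A set $B$ \emph{covers the traps} if $Q_B(h)\le0$ for every $h$ supported on a set of measure at most $1/\Gamma$.
\end{defn}

The algorithm never finds such a set; it is used only in the analysis.

For a walk $\omega=(X_0,\dots,X_\ell)$, let $o_\omega(v)$ be the number of visits to $v$, where $X_0$ and $X_\ell$ count $1/2$ each. For a function $y$ and a set $B$, write $y(\omega)=\sum_vo_\omega(v)y(v)$ and $o_\omega(B)=\sum_{v\in B}o_\omega(v)$. The following test looks for walks that have not spread out.

\begin{center}
\begin{tabular}{|p{0.9\textwidth}|}\hline
$\mathbf{Test}(\omega)$, for a walk of length $\ell\in\{t,2t\}$\\\hline\hline
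1. Run $\mathrm{Poisson}(s)$ new walks of length $t$ from $X_0$.\\\hline
2. If $\ell=t$, flag $\omega$ when one of them ends at $X_t$.\\\hline
3. If $\ell=2t$, also run $\mathrm{Poisson}(s)$ new walks of length $t$ from $X_{2t}$. Flag $\omega$ when the two families have a common endpoint.\\\hline
\end{tabular}
\end{center}

Let $a(\omega)$ be the probability that $\omega$ is flagged. In both cases, $a(\omega)\le s^2P^\ell(X_0,X_\ell)$ by a union bound. We first show that flagged walks spend a constant part of their time in $B$.

\begin{lem}\label{lem:flag}
Suppose that $B$ covers the traps. For a stationary walk of length $\ell\in\{t,2t\}$,
\[
\E\big[a(\omega)\,1\{o_\omega(B)\le\ell/4\}\big]\le2\Gamma^{-5}.
\]
\end{lem}
\begin{proof}
Fix $X_0=u$. Let $T$ be the set of states $v$ with $P^j(u,v)\ge\Gamma^6/N$ for some $j\le\ell$. Then $\mu(T)\le(2t+1)\Gamma^{-6}\le1/\Gamma$.

Consider the walks that are outside $T$ for the first time at step $j$. On this event, $X_j$ takes each value with probability at most $\Gamma^6/N$. Since $P$ is doubly stochastic, so does $X_\ell$. Hence the walks that do not stay in $T$ contribute at most
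\[
(2t+1)\frac{\Gamma^6}{N}\sum_vs^2P^\ell(u,v)\le2(2t+1)\Gamma^{-6}\le\Gamma^{-5}.
\]

For the other walks, let $V=\gamma(1-2\cdot1_B)$, and let $P_T$ be the principal submatrix of $P$ on $T$. For $h$ supported on $T$, the inequality $Q_B(h)\le0$ gives
\[
\langle h,Ph\rangle\le\langle h,(1-V)h\rangle\le\langle h,e^{-V}h\rangle .
\]
So the positive semidefinite matrix $e^{V/2}P_Te^{V/2}$ has norm at most $1$, and each row of its $\ell$-th power sums to at most $\sqrt N$. The sum of row $u$ is $\E[e^{V(\omega)}1\{\omega\subseteq T\}]$. If $o_\omega(B)\le\ell/4$, then $V(\omega)\ge\gamma t/2\ge6\ln M$. So these walks have probability at most $\sqrt NM^{-6}\le\Gamma^{-5}$.
\end{proof}

Now we define the penalty. Let $\Lambda=\Gamma^4$ and $\beta=\Gamma^{-2}$.

\begin{center}
\begin{tabular}{|p{0.9\textwidth}|}\hline
$y=\mathbf{Penalty}(P)$\\\hline\hline
1. For every walk $\omega$ of length $t$ or $2t$, create $\mathrm{Poisson}\big(\Lambda\prod_iP(X_i,X_{i+1})\big)$ copies, called candidates. Give each a uniform rank in $[0,1]$ and test it.\\\hline
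2. Join each pair of flagged candidates $\omega,\omega'$ independently with probability $1-\exp\big(-\beta\sum_vo_\omega(v)o_{\omega'}(v)\big)$.\\\hline
3. In order of rank, accept each flagged candidate that has no accepted neighbor.\\\hline
4. Let $y=\beta\sum_{\omega\text{ accepted}}o_\omega$.\\\hline
\end{tabular}
\end{center}

The weight of the flagged walks that survive the penalty is
\[
\Psi(y)=\sum_{\ell\in\{t,2t\}}\E_\omega\big[a(\omega)e^{-y(\omega)}\big],
\]
where $\omega$ is a stationary walk of length $\ell$. The key lemma says that $\Psi$ becomes polynomially small, while the total penalty is proportional to the measure of the traps.

\begin{lem}\label{lem:penalty}
We have $\E\Psi(y)\le\Gamma^{-2}$ and $\E\norm y^2\le157\lambda^2$. If $B$ covers the traps, then
\[
\E\norm y_1\le192\lambda\mu(B)+10\Gamma^{-1/2}.
\]
\end{lem}
\begin{proof}
Let $y_\rho$ be the penalty from the accepted candidates of rank less than $\rho$. Given all earlier candidates, a candidate $\omega$ of rank $\rho$ is accepted with probability exactly $a(\omega)e^{-y_\rho(\omega)}$. For each length, the intensity of the candidates is $\Lambda N$ times the law of a stationary walk. So for every $F\ge0$,
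\begin{equation}\label{eq:rate}
\E\sum_{\omega\text{ accepted}}F(\omega,y_{\mathrm{rank}(\omega)})
=\Lambda N\sum_\ell\int_0^1\E\big[a(\omega)e^{-y_\rho(\omega)}F(\omega,y_\rho)\big]\,d\rho .
\end{equation}
Let $J$ be the expected number of accepted candidates and let $Y=\E\norm y_1$. Every walk has length at least $t$, so $\beta J/N\le Y/t$.

Accepting $\omega$ at rank $\rho$ increases $\sum_vy(v)^2$ by at most $2\beta y_\rho(\omega)+4\beta^2t^2\le\beta(2y_\rho(\omega)+1)$. Put $L=\ln\Lambda\le4\lambda t$. Since $ze^{-z}\le L/\Lambda$ for $z\ge L$, equation \eqref{eq:rate} shows that the terms $y_\rho(\omega)$ that exceed $L$ have expected sum at most $2NL$. The other terms have expected sum at most $LJ$. Therefore
\begin{equation}\label{eq:second}
\E\norm y^2\le3L\beta(J/N+2)\le12\lambda Y+1/\Gamma .
\end{equation}
As $Y^2\le\E\norm y^2$ and $1/\Gamma\le\lambda^2$, we get $Y\le13\lambda$ and $\E\norm y^2\le157\lambda^2$.

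The penalty only increases, so \eqref{eq:rate} with $F=1$ gives $J\ge\Lambda N\,\E\Psi(y)$. Hence $\E\Psi(y)\le Y/(\beta t\Lambda)\le\Gamma^{-2}$.

Finally, by Lemma \ref{lem:flag}, the accepted walks with $o_\omega(B)\le\ell/4$ contribute at most $8t\beta\Lambda\Gamma^{-5}\le\Gamma^{-2}$ to $Y$. Every other accepted walk puts a quarter of its penalty on $B$. By the Cauchy--Schwarz inequality and \eqref{eq:second},
\[
Y\le4\sqrt{\mu(B)(12\lambda Y+1/\Gamma)}+\Gamma^{-2}\le Y/2+96\lambda\mu(B)+5\Gamma^{-1/2}.\qedhere
\]
\end{proof}

To evaluate $y$ locally, we use the following result.

\begin{thm}[\cite{YYI}]\label{thm:yyi}
Order the nodes of a graph with $p$ nodes and $q$ edges uniformly at random. To decide whether a node is in the greedy maximal independent set, recursively decide its earlier neighbors in increasing order, and stop at the first one that is in the set. The expected number of calls, summed over all starting nodes, is $O(p+q)$.
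\end{thm}

\begin{lem}\label{lem:local}
Outside an event of probability $O(1/M)$, the value of $y$ at a uniform state can be computed in expected time $\Gamma^{O(1)}\sqrt M$. All answers are consistent with one function $y$.
\end{lem}
\begin{proof}
We generate the process lazily and store every random choice. To list the candidates through a new state $v$, take each length $\ell$ and position $i\le\ell$. Draw $\mathrm{Poisson}(\Lambda)$ walks with $X_i=v$ by running the chain in both directions. Keep those that visit $v$ first at position $i$ and avoid all states listed before. Together with the stored candidates through $v$, this list has the correct distribution because $P$ is symmetric.

By Poisson tail bounds, outside an event of probability $O(1/M)$, every list takes at most $\Gamma^5$ draws, every state lies on at most $\Gamma^5$ candidates, and every test uses $O(s+\Gamma^5)$ walks. This event does not depend on the ranks. Then the graph of step 2 has at most $N\Gamma^5$ nodes and degree at most $(2t+1)\Gamma^5$. The neighbors of a node are found in time $\Gamma^{O(1)}\sqrt M$.

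To compute $y(v)$, we decide each flagged candidate through $v$. A candidate contains at most $2t+1$ states. So Theorem \ref{thm:yyi} bounds the expected number of calls, averaged over $v$, by $\Gamma^{O(1)}$.
\end{proof}

The embedding records weighted collisions with $R=\lceil\Gamma^{17}\rceil$ landmarks. Let $k=\lceil\sqrt M\rceil+R$.

\begin{center}
\begin{tabular}{|p{0.9\textwidth}|}\hline
$\varphi=\mathbf{Embed}(P,y)$\\\hline\hline
1. Draw uniform states $v_1,\dots,v_R$. Run and store $k$ walks of length $t$ from each.\\\hline
2. When $\varphi(u)$ is first requested, run $k$ walks of length $t$ from $u$.\\\hline
3. Let $\varphi^\circ_i(u)=\frac{M}{Rk^2}\sum e^{-y(\omega)-y(\omega')}$. The sum is over the walks $\omega$ from $u$ and $\omega'$ from $v_i$ with the same endpoint. Evaluate $y$ only on these walks.\\\hline
4. Let $\varphi(u)=\varphi^\circ(u)/4$ if $\sum_i\varphi^\circ_i(u)\le4$, and $\varphi(u)=0$ otherwise.\\\hline
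\end{tabular}
\end{center}

Let $K=e^{-y/2}Pe^{-y/2}$ be the penalized chain. It is positive semidefinite, its entries are nonnegative, and its rows sum to at most $1$. The entry $K^\ell(u,v)$ is the expectation of $e^{-y(\omega)}1\{X_\ell=v\}$ for a walk from $u$.

\begin{lem}\label{lem:estimate}
Fix $y$ and a vector-valued function $g$ with $|g|\le1$ everywhere. Then
\[
\E\Big\lVert\frac{4N}{M}\sum_i\varphi_i\,g(v_i)-K^{2t}g\Big\rVert^2\le10\big(\Gamma^{-2}+8\Psi(y)\big).
\]
\end{lem}
\begin{proof}
Let $F_g(u)=\frac NM\sum_i\varphi^\circ_i(u)g(v_i)$. Its expectation is $(K^{2t}g)(u)$. Write $p_u=P^t(u,\cdot)$ and
\[
\tilde P(u,v)=\sum_{z:\ p_u(z),\,p_v(z)\le1/s}p_u(z)p_v(z).
\]
Call a collision at $z$ between walks from $u$ and $v$ \emph{light} if $p_u(z)\le1/s$, $p_v(z)\le1/s$ and $\tilde P(u,v)\le1/s^2$. Otherwise call it \emph{heavy}.

\emph{Heavy collisions.} If $p_u(z)>1/s$, the walk from $u$ to $z$ has $a>1/2$, and the same holds for $v$. If $\tilde P(u,v)>1/s^2$, the concatenated walk has $a>1/4$. Indeed, each state $z$ in the sum defining $\tilde P$ is a common endpoint in $\mathbf{Test}$ independently with probability at least $(1-1/e)^2s^2p_u(z)p_v(z)$. For uniform $u$, the expected length of the heavy part of $F_g(u)$ is at most $\E_\omega[e^{-y(\omega)}1\{\omega\text{ heavy}\}]$, where $\omega$ is stationary of length $2t$. Both halves of $\omega$ are stationary, so this is at most $4\Psi(y)$.

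\emph{Light collisions.} Fix $u$. The light part is $N/(Rk^2)$ times a sum of $Rk^2$ terms, each bounded in length by the indicator of a light collision. A landmark walk has a uniform endpoint, so each indicator has mean at most $1/N$. Two terms are independent unless they share a landmark or a walk from $u$. The dependent pairs are as follows.
\begin{center}
\begin{tabular}{|l|c|c|}\hline
Shared by the two terms & Number of pairs & Probability of both\\\hline
both walks & $Rk^2$ & $\le1/N$\\
the landmark and exactly one walk & $\le2Rk^3$ & $\le1/(Ns)$\\
only the landmark & $\le Rk^4$ & $\le1/(Ns^2)$\\
only the walk from $u$ & $\le R^2k^3$ & $\le1/N^2$\\\hline
\end{tabular}
\end{center}
The third row uses $\E_v[\tilde P(u,v)^2\,1\{\tilde P(u,v)\le s^{-2}\}]\le1/(Ns^2)$. The products of the means of dependent terms add at most $1/R+1/k$ to the variance. In total, the variance is at most $7\Gamma^{12}/R\le\Gamma^{-4}$.

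Thus $\E\norm{F_g-K^{2t}g}_1\le\xi$, where $\xi=\Gamma^{-2}+8\Psi(y)$. Step 4 sets $\varphi(u)=0$ only if $F_1(u)>2$. Since $K^{2t}1\le1$, the case $g=1$ shows that this has probability at most $\xi$ for uniform $u$. So after step 4 the mean error is at most $2\xi$, and the error is at most $5$ at every state.
\end{proof}

Using Lemmas \ref{lem:penalty}, \ref{lem:local} and \ref{lem:estimate}, we obtain the embedding theorem. As with the sparsifier of \cite{Lee}, the guarantee holds for each function separately.

\begin{thm}\label{thm:embed}
Let $x$ be a vector-valued function with $|x|\le1$ everywhere, and put $\eta=\En(x)+\norm y_1+\Gamma^{-1/2}$. With probability $0.99$, there is a matrix $A$ with $R$ columns, each of length at most $4\sqrt\Gamma$, such that $\hat x=A\varphi$ satisfies
\[
\norm{\hat x-x}^2\le100\eta/\lambda,\qquad\En(\hat x)\le4\eta .
\]
Moreover, consider $\Gamma^{O(1)}$ states, each uniformly distributed, chosen independently of $y$ and $\varphi$. With probability $0.99$, we can evaluate $y$ and $\varphi$ at all of them in time $\Gamma^{O(1)}\sqrt M$.
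\end{thm}
\begin{proof}
Let $\En_K(f)=\langle f,(I-K)f\rangle$ and $D=e^{-(y(X_0)+y(X_1))/2}$. Then
\[
\En_K(f)=\tfrac12\E\big[D\,|f(X_0)-f(X_1)|^2\big]+\E\big[(1-D)|f(X_0)|^2\big].
\]
It follows that $\En_K(x)\le\En(x)+\norm y_1$, and that $\En(f)\le2\En_K(f)$ for every $f$.

Let $\tau=\lfloor\ln\Gamma/5\rfloor$ and $r=\lceil2t/\tau\rceil\le25/\lambda$. Consider the polynomial
\[
p(z)=\sum_{j=\tau}^{2\tau}\binom{2\tau}{j}z^j(1-z)^{2\tau-j}=z^\tau q(z).
\]
On $[0,1]$ we have $0\le p\le1$, and Markov's inequality for the binomial distribution gives $1-p(z)\le2(1-z)$. The absolute values of the coefficients of $q$ sum to at most $9^\tau\le\sqrt\Gamma$. Put $f=p(K^r)x$. By the spectral theorem,
\[
\norm{f-x}^2\le2\langle x,(I-K^r)x\rangle\le2r\,\En_K(x),\qquad\En(f)\le2\En_K(f)\le2\En_K(x).
\]
Also $f=K^{2t}g$ for $g=K^{r\tau-2t}q(K^r)x$, and $|g|\le\sqrt\Gamma$ everywhere. Let the $i$-th column of $A$ be $\frac{4N}Mg(v_i)$. Lemmas \ref{lem:penalty} and \ref{lem:estimate} give $\E\norm{\hat x-f}^2\le90/\Gamma$. So $2\norm{\hat x-f}^2\le\Gamma^{-1/2}$ with probability $0.99$. Both bounds follow from the triangle inequality.

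For a uniform $u$, the expected number of collisions is $Rk^2/N=\Gamma^{O(1)}$. The collisions and the states on the colliding walks do not depend on $y$. Every state is expected to occur on these walks equally often. So the time bound follows from Lemma \ref{lem:local} and Markov's inequality.
\end{proof}

\section{Applications}

The applications have a common pattern. If the penalty is large, then no small set covers the traps, and this already implies that a sparse balanced cut exists. If the penalty is small, it suffices to search among the linear functions of $\varphi$.

\subsection{The Spectral Relaxation}

Both cases use the following way to combine functions. For real functions $h_1,h_2,\dots$, let $B_i=\{u:\sum_{j\le i}h_j(u)^2>1\}$. Call $h$ \emph{centered} if $(\E h)^2\le\norm h^2/32$. The next lemma holds for chains and for regular graphs.

\begin{lem}\label{lem:peel}
Let $0<a\le1/32$.
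\begin{enumerate}
\item Let $h_1,\dots,h_m$ be centered, with $|h_i|\le1$ and $Q_{B_{i-1}}(h_i)\ge0$. Then $\sum_iQ_{B_{i-1}}(h_i)\le2$. If $\mu(B_{m-1})\le1/32$ and $\mu(B_m)\ge a$, then $\gamma_{a/3}\le2\gamma$.
\item If $\gamma_{a/3}>2\gamma$, there is a set $B$ with $\mu(B)<a$ such that $Q_B(h)\le0$ for every centered $h$. In particular, $B$ covers the traps.
\end{enumerate}
\end{lem}
\begin{proof}
Let $v=(h_1,\dots,h_m)$ and $Z=\sum_i\norm{h_i1_{B_{i-1}^c}}^2$. The contribution of a state $u$ to $Z$ is at most $\min(|v(u)|^2,2)$, and it exceeds $1$ if $u\in B_m$. So $\mu(B_m)\le Z\le2$. Summing the values $Q_{B_{i-1}}(h_i)$ gives
\[
0\le\sum_iQ_{B_{i-1}}(h_i)=2Z-\norm v^2-\En(v)/\gamma .
\]
Since $\norm v^2\ge Z$, this sum is at most $2$, and we have $\norm v^2\le2Z$ and $\En(v)\le\gamma Z$.

Let $\bar v$ be the projection of $v$ onto the ball of radius $\sqrt2$. Then $\norm{\bar v}^2\ge Z$ and $\En(\bar v)\le\gamma Z$. As $\bar v=v$ outside $B_{m-1}$,
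\[
|\E\bar v|\le|\E v|+\sqrt{\mu(B_{m-1})}\,\norm v\le\norm v/\sqrt8 .
\]
Hence $\Var(\bar v)\ge3Z/4$, and the function $\bar v/\sqrt2$ proves (1).

For (2), while some centered $h$ has $Q_B(h)>0$ for the current set $B$, scale it to have maximum absolute value $1$ and append it. Each step adds at least $1/(2N)$ to $Z$, so the process stops. By (1), $\mu(B)$ never reaches $a$. A function supported on a set of measure at most $1/32$ is centered, which gives the last claim.
\end{proof}

Let $c_1=1/40000$, let $C_0$ be a large absolute constant, and let $\nu=b/(512R\Gamma)$. Every estimate in steps 2 and 3 below uses $\Gamma^{O(1)}$ new samples of $(X_0,X_1)$. By Hoeffding's inequality, with probability $0.99$ all of them have error at most $\nu/2$, in the Euclidean or operator norm.

\begin{center}
\begin{tabular}{|p{0.9\textwidth}|}\hline
$\mathbf{EstimateGap}(P,\delta,\gamma,b)$\\\hline\hline
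1. Average $y$ over $\lceil C_0/b^2\rceil$ uniform states. Accept if the average exceeds $c_1\lambda b$.\\\hline
2. Let $\bar\varphi$ be an empirical mean of $\varphi$. Write $h_w=w\cdot(\varphi-\bar\varphi)/2$. Let $B=\emptyset$.\\\hline
3. Repeat at most $2/\nu+1$ times:\\\hline
3a. Estimate the matrix of the quadratic form $w\mapsto Q_B(h_w)$. Find a unit vector $w$ that maximizes the estimate up to $\nu/2$. Reject if its value is below $2\nu$.\\\hline
3b. Append $h_w$ to the list $h_1,h_2,\dots$ and update $B$. Estimate $\mu(B)$, and accept if the estimate is at least $b/200$.\\\hline
\end{tabular}
\end{center}

\begin{thm}\label{thm:chainmain}
Assume $\Gamma\ge(C_0/(b\lambda))^4$, and let $c_2=c_1/10^5$. With probability $0.9$, $\mathbf{EstimateGap}$ runs in time $\Gamma^{O(1)}\sqrt M$, accepts if $\gamma_b(P)\le c_1\lambda$, and rejects if $\gamma_{c_2b}(P)>2\gamma$.
\end{thm}
\begin{proof}
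Membership in $B$ is a function of $\varphi$, so Theorem \ref{thm:embed} gives the running time. Assume that all estimates in steps 2 and 3 are accurate. Every appended function has $|h_w|\le1$ and $\norm{h_w}^2\ge Q_B(h_w)\ge\nu$. It is centered because $|\E h_w|\le\nu/4$. By Lemma \ref{lem:peel}, the loop ends with a decision. At step 3a we always have $\mu(B)\le b/100$.

Suppose $\gamma_{c_2b}(P)>2\gamma$. By Lemma \ref{lem:peel}, a set of measure less than $3c_2b$ covers the traps. Lemma \ref{lem:penalty} gives $\E\norm y_1\le c_1\lambda b/100$, so step 1 accepts with probability at most $0.01$. Step 3b accepts only if $\mu(B)\ge b/400$. That would give $\gamma_{b/1200}(P)\le2\gamma$, a contradiction.

Suppose now that $|x|\le1$, $\sigma^2=\Var(x)\ge b$ and $\En(x)\le c_1\lambda\sigma^2$. By the bound on $\E\norm y^2$ and Chebyshev's inequality, with probability $0.98$ either step 1 accepts or $\norm y_1\le2c_1\lambda b$. In the second case, Theorem \ref{thm:embed} applies with $\eta\le4c_1\lambda\sigma^2$. It gives $\hat x=A\varphi$ with $\norm{\hat x-x}\le\sigma/10$ and $\En(\hat x)\le\gamma\sigma^2/100$. Let $z=\hat x-\E\hat x$. Whenever $\mu(B)\le b/100$, we have
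\[
\norm z\ge0.9\sigma,\qquad\norm{z1_B}\le2\sqrt{\mu(B)}+0.1\sigma\le0.3\sigma .
\]
So the coordinates of $z$ satisfy $\sum_jQ_B(z_j)\ge b/2$. The squared lengths of the rows of $A$ sum to at most $16R\Gamma$. Hence, if $\bar\varphi$ were the exact mean, the form in step 3a would have an eigenvalue of at least $4\nu$. The errors in the mean, the matrix and the maximization each cost at most $\nu/2$. So step 3a never rejects, and the algorithm accepts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\delta'=20\delta$, $b'=b/2$, $\lambda=\varepsilon/c_1$ and $\gamma=12\lambda/\delta'$. We may assume that $\varepsilon/\delta$ is below any fixed absolute constant. Otherwise, for large $C$, no graph has $\gamma_{cb}>C\varepsilon/\delta$, and we accept. In particular, $\gamma\le1/8$.

Take the chain of Lemma \ref{lem:chain} with $\theta=c_2b'/16$. Then $n\le M=O(n^{1+\delta})$, and $\Gamma=M^{\delta'}\ge(b\varepsilon)^{-10}\ge(C_0/(b'\lambda))^4$. Run $\mathbf{EstimateGap}(P,\delta',\gamma,b')$. It draws only $\Gamma^{O(1)}$ uniform states, so a sampling error $\xi=\Gamma^{-O(1)}$ suffices. We stop the run if it exceeds its time bound $\Ot(n^{1/2+O(\delta)})$.

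If $\gamma_b(G)\le\varepsilon$, then $\gamma_{b'}(P)\le c_1\lambda$. If $\gamma_{c_2b/4}(G)>16\gamma$, then $\gamma_{c_2b'}(P)>2\gamma$. Since $16\gamma=O(\varepsilon/\delta)$, the result follows from Theorem \ref{thm:chainmain}.
\end{proof}

\subsection{Balanced Separator Problem}

In the corollaries, $c$ and $C$ denote suitable absolute constants, and $0<\delta\le c$.

\begin{cor}\label{cor:sep}
For $b,\varepsilon\ge n^{-\delta}$, there is an $\Ot(n^{1/2+C\delta})$ time algorithm that distinguishes $\Phi_b(G)\le\varepsilon$ from $\Phi_{cb}(G)>C\sqrt{\varepsilon/\delta}$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} with $2\delta$, $b/2$ and $2\varepsilon$, and use both inequalities of Lemma \ref{lem:round}.
\end{proof}

\subsection{Testing the Spectral Gap}

Let $G$ be $d$-regular. For a multigraph $H$ on the same vertices, let $\mathrm{gap}(H)$ be the second smallest eigenvalue of its Laplacian, divided by $d$.

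\begin{cor}
Fix $\delta$ and $b,g\in(0,1)$. In time $\Ot(n^{1/2+C\delta})$ we can distinguish the following cases.
\begin{enumerate}
\item Adding and deleting at most $cgb\,dn$ edges turns $G$ into some $H$ with $\mathrm{gap}(H)\ge g$.
\item No $H$ of maximum degree at most $5d$, obtained by adding at most $b\,dn$ edges, has $\mathrm{gap}(H)\ge c\delta g$.
\end{enumerate}
\end{cor}
\begin{proof}
In the first case, $\En(x)\ge g\Var(x)-4cgb$ whenever $|x|\le1$. So $\gamma_{8cb}(G)\ge g/2$.

We claim that $\gamma_{b/96}(G)\le6c\delta g$ in the second case. Otherwise, apply Lemma \ref{lem:peel} with $\gamma=3c\delta g$ to get a set $B$ with $\mu(B)<b/32$. Give each $u\in B$ four private vertices outside $B$, and join $u$ to each by $d$ parallel edges. Let $\En'(h)$ be the sum of the squared differences of $h$ over the new edges, divided by $dn$. Then $4\norm{h1_B}^2\le2\norm{h1_{B^c}}^2+2\En'(h)$. For $h$ of mean zero, $Q_B(h)\le0$ now gives
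\[
\En(h)\ge\gamma\big(\norm{h1_{B^c}}^2-\norm{h1_B}^2\big)\ge\gamma\norm h^2/3-\En'(h).
\]
So the new graph has gap at least $c\delta g$, a contradiction. For small $c$, Theorem \ref{thm:main} distinguishes the two cases.
\end{proof}

\subsection{Other applications}

If small sets expand, the embedding also removes the square root. This covers, for example, all regular graphs of degree at least $2n^{1-\delta}$. Here we bound only the number of queries.

\begin{cor}
Fix $\delta,b,\psi>0$. Let $G$ be regular, and suppose that every set of at most $n^{1-\delta}$ vertices has conductance at least $\psi$. For $\varepsilon\ge n^{-\delta/4}$, we can distinguish $\Phi_b(G)\le\varepsilon$ from $\Phi_{cb}(G)>C\varepsilon/(\delta\psi)$ with $\Ot(n^{1/2+C\delta})$ queries.
\end{cor}
\begin{proof}
Let $P$ be the lazy walk, $M=n$ and $\gamma=\psi^2/4$. By \eqref{eq:cheeger}, the empty set covers the traps. So $\norm y_1\le1000\Gamma^{-1/2}$ with probability $0.99$. If $\varepsilon>\lambda/9000$, use Corollary \ref{cor:sep}.

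Otherwise, let $S$ attain $\Phi_b\le\varepsilon$, and apply Theorem \ref{thm:embed} to $x=1_S$. For large $n$ we have $\eta\le\varepsilon\mu(S)$. The set $W=\{|\hat x-x|\ge1/3\}$ has $\mu(W)\le900\varepsilon\mu(S)/\lambda\le\mu(S)/10$. Let $T=\{\hat x>z\}$, with $z$ uniform in $[1/3,2/3]$. Then $T$ agrees with $S$ outside $W$, so
\[
\E_z\,\En(1_T)\le\En(1_S)+3\sqrt{2\En(\hat x)\mu(W)}=O(\varepsilon\mu(S)/\sqrt\lambda).
\]
Thus some halfspace in the image of $\varphi$ defines an $\Omega(b)$-balanced cut of conductance $O(\varepsilon/\sqrt\lambda)$. Halfspaces, and the edge sets that they cut, have VC dimension $O(R)$. So $\Gamma^{O(1)}$ sampled edges estimate the measure and the cut value of all of them to within $\varepsilon b/100$. We accept if one of them is such a cut.
\end{proof}

\section{Lower Bound}

In this section, we show that a ratio $O(1/\delta)$ requires $n^{1/2+\Omega(\delta)}$ queries. Bounds of this form, from noisy parities on a random graph, are due to Chiplunkar, Kapralov, Khanna, Mousavifar and Peres \cite{CKKMP}. We include a short proof of the version that matches Theorem \ref{thm:main}. A bisection of conductance $\varepsilon$ gives $\gamma_b\le2\varepsilon$ for all $b\le1$.

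\begin{thm}\label{thm:lower}
For every $b>0$ there are $d$ and $c>0$ such that the following holds for every fixed $\varepsilon\in(0,1/4)$. It takes $n^{1/2+c\varepsilon}$ queries to distinguish $d$-regular graphs with $\Phi_{1/2}\le\varepsilon$ from those with $\gamma_b\ge1/2$.
\end{thm}
\begin{proof}
Let $H$ be a random $d$-regular graph on $n/2$ vertices from the configuration model. It is simple with constant probability, so conditioning on this preserves the $o(1)$ bounds below. Given signs $\sigma_e$, let $G$ join $(u,j)$ to $(v,j\sigma_{uv})$ for every edge $uv$ and $j=\pm1$. Mark each edge independently with probability $1-\varepsilon$.

In the planted model, draw uniform $z_v=\pm1$. Set $\sigma_{uv}=z_uz_v$ on the marked edges, and let the other signs be uniform. With probability $1-o(1)$, the set $\{(v,z_v)\}$ is a bisection of conductance at most $\varepsilon$.

In the null model, all signs are uniform. With probability $1-o(1)$, the nontrivial eigenvalues of $H$ are $O(\sqrt d)$ \cite{Fri}. By Hoeffding's inequality, the signed adjacency matrix has bilinear form $O(n\sqrt d)$ on all pairs of sign vectors. Grothendieck's inequality extends this to vectors in the unit ball. Splitting $x$ into its even and odd parts gives $\En(x)\ge\Var(x)-O(d^{-1/2})$ whenever $|x|\le1$. So $\gamma_b\ge1/2$ for large $d$.

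Consider a deterministic algorithm making $q=n^{1/2+c\varepsilon}$ queries, each of which reveals an edge of $H$ and its sign. Given $H$ and the marks, a transcript whose marked edges form a forest is equally likely in both models. So it suffices to show that the algorithm is unlikely to see a marked cycle in the null model. There the marks are independent of the transcript.

Each new answer is uniform among $\Omega(n)$ free half-edges. Let $r=\lfloor\frac1{10}\log_dn\rfloor$. With probability $1-o(1)$, at most $J=n^{3c\varepsilon}$ queries close a cycle, and the explored graph has girth more than $2r+2$.

Suppose that the edge $uv$ closes a cycle. In the component explored before it, repeatedly delete leaves other than $u$ and $v$. What remains has $\sum_w(\deg w-2)_+\le2J$, so it contains at most $2J+2$ paths of length $r$ from $v$. A marked cycle completed by $uv$ contains one of these paths. Hence a marked cycle has probability at most $J(2J+2)(1-\varepsilon)^r+o(1)$. This is $o(1)$ for $c=1/(100\ln d)$, and Yao's principle completes the proof.
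\end{proof}

\section*{Appendix}

The first lemma is the usual Cheeger rounding, applied repeatedly.

\begin{lem}\label{lem:round}
For every graph, $\gamma_{b/2}\le2\Phi_b$ and $\Phi_{b/8}\le7\sqrt{\gamma_b}$.
\end{lem}
\begin{proof}
For the first inequality, take $x=1_S$. For the second, take norms with respect to $\pi$. For a real function $h$, consider the level sets $T_z^\pm=\{\pm h>\sqrt z\}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cheeger}
\sum_\pm\int_0^\infty\En(1_{T_z^\pm})\,dz\le\tfrac12\E\big[|h(X_0)-h(X_1)|\,(|h(X_0)|+|h(X_1)|)\big]\le\sqrt{2\En(h)}\,\norm h .
\end{equation}
Let $x$ attain $\gamma_b$, with variance $\sigma^2\ge b$. Let $h_j$ be its $j$-th coordinate minus a median. Then all level sets have measure at most $1/2$, and $\sum_j\norm{h_j}^2\le2\sigma^2$. If $\pi(S)\le b/8$, then $\sum_j\norm{h_j1_{S^c}}^2\ge\sigma^2-4\pi(S)\ge\sigma^2/2$.

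Summing \eqref{eq:cheeger} over $j$, we find a level set $T$ with $\pi(T\setminus S)>0$ and $\En(1_T)\le4\sqrt{\gamma_b}\,\pi(T\setminus S)$. Start from $S=\emptyset$ and add such sets until $\pi(S)>b/8$. Then $\pi(S)\le5/8$ and $\En(1_S)\le4\sqrt{\gamma_b}\,\pi(S)$. The smaller of $S$ and $S^c$ is the required set.
\end{proof}

The last lemma uses two known procedures, each with expected time $\Ot(\sqrt n)\,\mathrm{poly}(1/\xi)$ on graphs without isolated vertices. One estimates the number of edges $m$ within a factor $1\pm\xi$ \cite{GR08}. The other samples an edge, with every probability within a factor $1\pm\xi$ of uniform \cite{ER}.

\begin{lem}\label{lem:chain}
Let $0<\theta,\xi\le1/10$. With probability $0.99$, we obtain access to a chain $P$ with $M=\lceil3n/\theta\rceil$ such that
\begin{enumerate}
\item $\gamma_{b/2}(P)\le\gamma_b(G)$ for all $b$.
\item If $a\ge16\theta$ and $\gamma_a(P)\le1/4$, then $\gamma_{a/2}(G)\le8\gamma_a(P)$.
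\end{enumerate}
A step takes constant time. The setup, and drawing a state within total variation distance $O(\xi)$ of uniform, take expected time $\Ot(\sqrt n)\,\mathrm{poly}(1/\xi)$.
\end{lem}
\begin{proof}
Compute $\hat m=(1\pm\xi)m$ and put $u=\theta\hat m/n$. Replace each vertex $v$ by $k_v=\lceil d(v)/u\rceil$ copies. Then $2m/u\le N\le2m/u+n$, so $N\le M\le2N$. From a copy of $v$, move to a random neighbor of $v$ with probability $d(v)/(2uk_v)$, and otherwise stay at $v$. Then choose a uniform copy of the current vertex. This matrix is symmetric. It is positive semidefinite because the walk on the vertices is lazy.

To draw a state, choose with equal probability a uniform vertex or a random endpoint of a sampled edge. Keep the chosen vertex $v$ with probability $k_v/\big(M(1/n+d(v)/(2\hat m))\big)\le1$, and output a uniform copy of it. An attempt succeeds with constant probability, and each state is output with probability $(1\pm O(\xi))/N$.

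For $x$ on the states, let $\bar x$ be its average over the copies of each vertex. Put $\kappa=2m/(uN)\in[1-\theta,1]$. Then
\[
\En_P(x)=\norm{x-\bar x}^2+\tfrac\kappa2\En_G(\bar x),\qquad\Var_P(x)=\norm{x-\bar x}^2+\Var_P(\bar x).
\]
The distribution $k_v/N$ dominates $\kappa\pi$. So if $|x|\le1$, then
\[
\kappa\Var_G(\bar x)\le\Var_P(\bar x)\le\Var_G(\bar x)+4\theta .
\]
Taking $x=\bar x$ gives (1). For (2), let $x$ attain $\gamma_a(P)$. Then $\Var_G(\bar x)\ge\frac34\Var_P(x)-4\theta\ge\frac12\Var_P(x)$, and $\En_G(\bar x)\le4\En_P(x)$.
\end{proof}

\end{document}
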